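\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,times}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\KR}{K_{\mathbb{R}}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\round}[1]{\lfloor #1\rceil}
\newcommand{\dist}[1]{[\![\,#1\,]\!]}
\newcommand{\nf}{\operatorname{nf}}
\newcommand{\ph}{\operatorname{ph}}
\newcommand{\bits}{\operatorname{bits}}

\title{Reducing circular security to worst-case ideal lattice problems.\\
Application to fully homomorphic encryption}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
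\maketitle

\begin{abstract}
The standard security notions for encryption say nothing about key cycles.
Symbolic analyses of protocols usually exclude such cycles. Lattice-based
fully homomorphic encryption needs them, and assumes that they are harmless.

We prove this circular security assumption from a worst-case one: the quantum
hardness of approximating shortest vectors in ideal lattices within polynomial
factors, which is the assumption Ring-LWE was founded on. More generally, we
show that LWE and Ring-LWE samples with a polynomial modulus remain
pseudorandom when they encrypt arbitrary polynomial-size circuits of
polynomially many secret keys. Neither polynomial is fixed in advance.

As a consequence, the same assumption yields fully homomorphic encryption for
circuits of unbounded depth, with no circularity hypothesis and no obfuscation.
The resulting public-key scheme is also fully secure for key-dependent
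messages in the standard model.
\end{abstract}

\section{Introduction}

An encryption scheme can satisfy the usual security definitions and still be
broken when keys encrypt one another in a cycle. This has long been an obstacle
to relating symbolic and computational models of security protocols. The
soundness theorem of Abadi and Rogaway~\cite{AR02} excludes key cycles, and
Comon-Lundh, Cortier and Z\u{a}linescu~\cite{CCZ10} showed that detecting them
is NP-complete for a bounded number of sessions. The other option is to
tolerate cycles~\cite{ABHS05}, using encryption that is secure for
\emph{key-dependent messages} (KDM)~\cite{BRS02,CL01}. As pointed out
in~\cite{CCZ10}, the difficulty is then to prove that an ordinary scheme has
this property without a random oracle.

The question gained importance with fully homomorphic encryption (FHE).
Gentry's bootstrapping technique~\cite{Gen09} publishes an encryption of the
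secret key under itself. The later schemes based on learning with errors (LWE)
and on its ring variant~\cite{BV11b,BGV12,Bra12,GSW13,BV14} do the same in order
to evaluate circuits of unbounded depth. LWE and Ring-LWE are supported by
reductions from worst-case lattice problems~\cite{Reg09,LPR13}, but these
reductions do not cover the cycle. Its security has remained a separate
conjecture; see Micciancio and Vaikuntanathan~\cite{MV24} for a systematic
account.

\paragraph{Extending the worst-case reduction to key cycles}
Our first contribution is a reduction that covers key-dependent messages. Let
$n$ be a power of two and $R=\Z[X]/(X^n+1)$. An adversary adaptively submits
indices $i$ and Boolean circuits $f$, and receives
\[
 \bigl(a,\ a s_i+e+f(s_1,\dots,s_\ell)\bigr)\in (R/qR)^2,
\]
where $s_1,\dots,s_\ell$ are the secret keys, $a$ is uniform and $e$ is a
rounded Gaussian of width at least $n^3$. We show that, for any polynomial
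modulus $q$, an adversary that distinguishes these answers from uniform pairs
yields a quantum algorithm approximating the shortest vector of every ideal of
$R$ within a polynomial factor (Theorem~\ref{th:main}). The result carries over
to plain LWE samples and to keys drawn from the error distribution
(Corollary~\ref{cor:kdm}). In particular it covers the relinearization,
key-switching and bootstrapping keys of homomorphic encryption, for these
distributions.

The hardness of this worst-case problem, Ideal-SVP, is the assumption from
which Lyubashevsky, Peikert and Regev derived Ring-LWE~\cite{LPR13}. It is not
known to follow from LWE or Ring-LWE, and we do not prove that these
average-case assumptions imply their own circular security. Quantum algorithms
heuristically solve Ideal-SVP in polynomial time within a factor
$\exp(\tilde O(\sqrt n))$~\cite{CDW17}. No efficient algorithm is known for
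polynomial factors, and we only use those.

\paragraph{Application to fully homomorphic encryption}
Our second contribution follows from the first. Under the same assumption,
there is a public-key scheme that evaluates all circuits with a single public
key of fixed size, and that is \emph{fully} KDM-secure: one choice of
parameters resists every polynomial number of keys and all polynomial-size
circuits of them (Theorem~\ref{th:fhe}). The scheme is assembled from known
components. What is new is that their security is proved. As far as we know,
neither property had been obtained from a worst-case lattice assumption.

\paragraph{Related work on key cycles}
KDM security for affine functions of the keys is known from
DDH~\cite{BHHO08} and from LWE~\cite{ACPS09}. Polynomials of bounded degree are
handled in~\cite{BGK11,MTY11,BV11a}, and circuits of bounded size
in~\cite{BHHI10,App14,WW23}. In these schemes the keys or ciphertexts grow with
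the bound. This suffices for some symbolic soundness results~\cite{BHHI10}, but
it does not support bootstrapping. Even the Ring-LWE relinearization key, an
encryption of multiples of $s^2$ under $s$, is outside their scope.

Full KDM security was known in the random oracle model~\cite{BRS02}, or from an
FHE scheme that is already assumed to be circular secure~\cite{BHHI10}. The
known route to unbounded FHE without such an assumption goes through
indistinguishability obfuscation~\cite{CLTV15}. Gentry~\cite{Gen10} related his
scheme to worst-case problems on ideal lattices, but kept the circularity
hypothesis for unbounded depth.

Two kinds of negative results constrain any proof. There are LWE-based schemes
that are secure in the usual sense and are broken by key
cycles~\cite{AP16,KW16}, so a proof has to use the structure of the scheme.
Moreover, reductions that treat the queried functions as black boxes cannot
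establish full KDM security~\cite{HH09,BHHI10}. Our reduction evaluates the
queried circuits gate by gate.

\paragraph{Encrypting functions of an unknown key}
As in~\cite{Reg09,LPR13}, we turn the adversary into a decoder. Given an ideal
$J$ and a point $\tau$ close to some $x\in J^{-1}$, the decoder simulates samples
whose secret is derived from $x$. Since it does not know $x$, it seems unable to
encrypt even $x^2$. We observe that $x^2$ lies in $J^{-2}$, which is again a
lattice of dimension $n$. If $v\in J^2$ is short, then $vx^2$ belongs to $R$,
and it differs from the known affine function $v(2\tau x-\tau^2)$ of $x$ only by
the tiny quantity $v(x-\tau)^2$. We show that this single relation lets the
decoder evaluate any circuit on $x$, with an error that does not depend on the
circuit.

The decoder thus consumes a short vector of $J^2$. In return, Regev's quantum
step produces a vector of $J$ whose length is about the square root of it. To
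find a short vector of an ideal $I$, we run LLL on $I^n$ and take $\log_2 n$
such square roots. This reduces the factor $2^n$ lost by LLL to a constant, at
a polynomial cost.

We borrow several other ideas. Ciphertexts that are polynomials in the secret
appear in~\cite{BV11a}, their scale-invariant product in~\cite{Bra12}, digit
extraction by squaring in~\cite{GHS12}, and Gaussian rounding of samples
in~\cite{BLPRS13}. Applying LLL to high powers of an ideal goes back to Gentry
and Szydlo~\cite{GS02}. The integer-valued polynomials of Section~\ref{sec:eval}
resemble those of Coppersmith's method~\cite{Cop97}.

\paragraph{Outline of the paper}
Section~\ref{sec:prelim} fixes the notation and recalls the results we use.
Section~\ref{sec:kdm} defines the security properties and states the main
theorem. In Section~\ref{sec:eval} we give rules for evaluating a circuit on an
unknown ring element, and prove that they are correct and run in polynomial
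time. Section~\ref{sec:red} uses them to prove the main theorem.
Section~\ref{sec:fhe} contains the application to FHE, and
Section~\ref{sec:concl} lists the questions left open.

\section{Ideal lattices and Gaussian distributions}\label{sec:prelim}

\subsection{Notation}

The security parameter $n$ ranges over the powers of two, and logarithms are in
base $2$. We let $R=\Z[\zeta]$ with $\zeta^n=-1$, $K=\mathbb{Q}(\zeta)$,
$\KR=K\otimes\mathbb{R}$ and $R_q=R/qR$. The \emph{coordinates} of $a\in\KR$ are
its coefficients in the basis $1,\zeta,\dots,\zeta^{n-1}$, and $\|a\|$ is their
Euclidean norm. We also use the norm $|a|=\max_\varphi|\varphi(a)|$, where
$\varphi$ ranges over the $n$ complex embeddings of $K$. Since
$\|a\|^2=\frac1n\sum_\varphi|\varphi(a)|^2$, we have
\[
 \|a\|\le|a|\le\sqrt n\,\|a\|,\qquad |ab|\le|a|\,|b|,\qquad \|ab\|\le|a|\,\|b\|.
\]
If the coordinates of $a$ lie in $[-\frac12,\frac12]$, then $|a|\le n/2$. We
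write $\round a\in R$ for coordinate-wise rounding, and
$\dist a=\min_{z\in R}|a-z|$.

Conjugation $a\mapsto\bar a$ sends $\zeta$ to $\zeta^{-1}$ and is an isometry.
The inner product $\langle a,b\rangle$ is the constant coordinate of $a\bar b$.
Hence the transpose of multiplication by $a$ is multiplication by $\bar a$.

\subsection{Ideal lattices}

A nonzero fractional ideal $J$ is a lattice in $\KR$, given to algorithms by a
basis. Its determinant is its norm $\mathrm N(J)$, and its dual $J^*$ is the
conjugate of $J^{-1}$. We let $\rho(J)=\mathrm N(J)^{1/n}$, which is
multiplicative in $J$. By the inequality of arithmetic and geometric means, a
nonzero $a\in J$ satisfies $\|a\|\ge|\mathrm N(a)|^{1/n}\ge\rho(J)$. Writing
$\lambda_1$ for the length of a shortest nonzero vector, we get
\begin{equation}\label{eq:min}
 \lambda_1(J)\ge\rho(J),\qquad \lambda_1(J^*)\ge1/\rho(J).
\end{equation}
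The LLL algorithm~\cite{LLL82} finds in polynomial time a nonzero $a\in J$ with
$\|a\|\le2^n\rho(J)$.

The problem \emph{Ideal-SVP$_\gamma$} is, given any nonzero ideal $I\subseteq R$,
to find with probability at least $2/3$ a nonzero $u\in I$ such that
$\|u\|\le\gamma\lambda_1(I)$.

\begin{assumption}\label{as:svp}
For every polynomial $\gamma$, no quantum polynomial-time algorithm solves
Ideal-SVP$_{\gamma(n)}$ for infinitely many $n$.
\end{assumption}

\subsection{Gaussian distributions}

Let $G_\sigma(a)=\exp(-\pi\|a\|^2/\sigma^2)$, extended to countable sets by
summation. The distribution $D_\sigma$ on $\KR$ has density $G_\sigma/\sigma^n$.
For a lattice coset $S$, the distribution $D_{S,\sigma}$ on $S$ is proportional
to $G_\sigma$. Distances between distributions are statistical distances.

\begin{lemma}\label{lem:gauss}
Let $L\subset\KR$ be a full-rank lattice, $c\in\KR$ and $\sigma>0$.
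\begin{enumerate}
\item If $\sigma\ge\sqrt n/\lambda_1(L^*)$, then
$G_\sigma(L+c)\in[1-2^{-n},1+2^{-n}]\cdot\sigma^n/\det L$. In particular,
$D_\sigma\bmod L$ is within $2^{-n}$ of uniform.
\item A sample of $D_{L,\sigma}$ has norm greater than $\sigma\sqrt n$ with
probability at most $2^{-n}$, and is zero with probability at most
$\det L/\sigma^n$.
\item The distance between $D_\sigma$ and its translate by $c$ is at most
$\|c\|/\sigma$. The expected norm of a sample of $D_\sigma$ is at most
$\sigma\sqrt n$.
\end{enumerate}
\end{lemma}

The first item is \cite[Lemma~3.2]{MR07} combined with Poisson summation. The
second is Banaszczyk's bound~\cite[Lemma~1.5]{Ban93}, together with the
inequality $G_\sigma(L)\ge\sigma^n/\det L$ given by Poisson summation. The third
is elementary. The only quantum ingredient is the following.

\begin{lemma}[{Regev~\cite[Lemma~3.14]{Reg09}}]\label{lem:regev}
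There is a quantum polynomial-time algorithm that takes an $n$-dimensional
lattice $L$, a number $d<\lambda_1(L^*)/2$, and an oracle returning the closest
vector of $L^*$ to any point within distance $d$ of $L^*$. Its output is within
$2^{-\Omega(n)}$ of $D_{L,\sigma}$, where $\sigma=\sqrt n/(\sqrt2\,d)$.
\end{lemma}

The oracle is queried on rational points of polynomial size. It can be
implemented by a bounded-error algorithm, amplified by majority vote and run
reversibly. As is customary, we describe algorithms that sample real Gaussians.
They are implemented with polynomially many bits of precision, which changes
their discrete outputs with probability at most $2^{-n}$.

\section{Key-dependent messages and security properties}\label{sec:kdm}

\subsection{Security games}

We fix integers $q=q(n)$ and $r=r(n)$, computable in time polynomial in $n$,
such that
\[ n^3\le r\le q. \]
The \emph{error distribution} $\chi$ is that of $\round e$ for $e\leftarrow D_r$.
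Its coordinates are independent, and we call their common distribution $\chi_1$.
An \emph{adversary} is a polynomial-time algorithm, classical or quantum, that
makes classical queries and outputs a bit.

\begin{definition}\label{def:kdm}
The adversary chooses a number $\ell$ of keys, in unary, and
$s_1,\dots,s_\ell$ are drawn independently and uniformly from $R_q$. The
adversary then makes adaptive queries $(i,f)$, where $f$ is a Boolean circuit
computing a function $R_q^\ell\to R_q$.
\begin{itemize}
\item In the \emph{real game}, the answer is
$(a,\ as_i+e+f(s_1,\dots,s_\ell))$, for a fresh uniform $a\in R_q$ and a fresh
$e\leftarrow\chi$.
\item In the \emph{ideal game}, the answer is a fresh uniform element of $R_q^2$.
\end{itemize}
The \emph{advantage} is the absolute difference between the probabilities of
output $1$ in the two games. Ring-LWE is \emph{fully KDM-secure} if every
adversary has negligible advantage.
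\end{definition}

For plain LWE, the keys and $a$ lie in $\Z_q^n$, the function $f$ takes values
in $\Z_q$, and the real answer is
$(a,\ \langle a,s_i\rangle+e+f(s_1,\dots,s_\ell))$ with $e\leftarrow\chi_1$. In
the variants with \emph{small keys}, each $s_i$ is drawn from $\chi$ and reduced
modulo $q$.

\begin{example}
The queries $f=0$ give the usual decision problems. The queries $(i,s_{i+1})$,
with indices modulo $\ell$, give a key cycle of length $\ell$. With a single
key, the functions $2^js^2$ give a relinearization key, and the functions
$2^j\phi(s)$, for an automorphism $\phi$ of $R$, give a rotation key. In plain
LWE, the products of a key bit with $2^j$, or with $-2^j$ times a key
coordinate, give the bootstrapping key of Section~\ref{sec:fhe}.
\end{example}

\subsection{Main result}

\begin{theorem}\label{th:main}
Let $Q\ge1$ and $1/\varepsilon\ge1$ be integer-valued polynomials in $n$, and
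let $\A$ be an adversary making at most $Q$ queries in the games of
Definition~\ref{def:kdm}. There is a quantum polynomial-time algorithm that
solves Ideal-SVP$_\gamma$ with
\[
 \gamma=32\,n^8\Bigl(\frac{qQ}{r\varepsilon}\Bigr)^2
\]
for every sufficiently large $n$ at which $\A$ has advantage at least
$\varepsilon$.
\end{theorem}

The number of keys and the size of the circuits affect the running time of this
algorithm, but not $\gamma$.

\begin{corollary}\label{cor:kdm}
Under Assumption~\ref{as:svp}, if $q/r$ is polynomially bounded, then Ring-LWE
and LWE are fully KDM-secure, both with uniform keys and with small keys.
\end{corollary}

Theorem~\ref{th:main} is proved in Sections~\ref{sec:eval}
and~\ref{sec:red}, and Corollary~\ref{cor:kdm} in Section~\ref{sec:cor}.

\section{Evaluating circuits on an unknown element}\label{sec:eval}

This section is deterministic and uses no hardness assumption. We consider an
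element $y\in R$ about which only the following information is available.

\begin{definition}
Let $B\ge1$ and $0<\delta\le1/2$ be rational. A \emph{$(B,\delta)$-hint} for
$y\in R$ is a pair $(t,w)\in K\times K^\times$ such that
\[
 wy^2\in R,\qquad |y-t|\le B,\qquad |w(y-t)^2|\le\delta.
\]
\end{definition}

\begin{example}
A hint linearizes squares. For $c\in K$, write $c/w=z+f$ with $z\in R$ and
$|f|\le n/2$. Then, modulo $R$,
\[
 cy^2\equiv fwy^2=fw(2ty-t^2)+fw(y-t)^2 .
\]
Thus $cy^2$ is congruent to a known affine function of $y$, up to an error of at
most $n\delta/2$.
\end{example}

In fact a hint linearizes every efficiently computable function. In the next
statement, $g$ is applied to the class of $y$, and its value divided by $2^p$ is
well defined modulo $R$.

\begin{theorem}\label{th:eval}
There is a deterministic algorithm that takes $t,w,B,\delta$, an integer $p\ge1$
in unary, and a Boolean circuit computing a function $g:R_{2^p}\to R_{2^p}$. It
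outputs $c_0,c_1\in K$, with the following properties.
\begin{enumerate}
\item (Correctness) If $(t,w)$ is a $(B,\delta)$-hint for $y$, then
$\dist{c_1y+c_0-2^{-p}g(y)}\le4nB\delta$.
\item (Termination) The running time is polynomial in the size of the input.
\end{enumerate}
\end{theorem}

The algorithm represents intermediate values by truncated power series in $y-t$.
Keeping many terms makes the error exponentially small, which leaves room for
any number of gates. The series is cut down to an affine function only at the
end.

\subsection{Evaluation rules}

\paragraph{Programs}
Let $\varpi=1-\zeta$. Recall that $R/\varpi R=\mathbb F_2$ and
$\varpi^nR=2R$. Since $1/\varpi=(1+\zeta+\dots+\zeta^{n-1})/2$, we have
$|1/\varpi|\le n/2$.

A \emph{program} is a sequence of instructions, each producing a value in
$R_{2^p}$. An instruction loads the input or a constant, or it adds, subtracts
or multiplies two earlier values, or it divides an earlier value $z$ by
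$\varpi$. A division is allowed only if $z$ is a multiple of $\varpi$, and it
may return any $z'$ with $\varpi z'=z$. The program \emph{computes} $g$ if, for
every input $y$ and all choices made by the divisions, every division is allowed
and the last value is $g(y)$.

\begin{lemma}\label{lem:prog}
From a Boolean circuit for $g$, a program computing $g$ can be constructed in
polynomial time.
\end{lemma}
\begin{proof}
Let $L=np$, so that $\varpi^LR=2^pR$. The input has a unique expansion
$y=\sum_{j<L}b_j\varpi^j$ with $b_j\in\{0,1\}$. If $z\equiv b\pmod\varpi$ with
$b\in\{0,1\}$, then $z^{2^L}\equiv b\pmod{\varpi^L}$. This is clear for $b=0$.
For $b=1$, it holds because squaring maps $1+\varpi^jR$ into $1+\varpi^{j+1}R$
for every $j\ge1$.

The program starts with $y_0=y$. For $i<L$, it computes $y_i^{2^L}$ by $L$
squarings, and then $y_{i+1}=(y_i-y_i^{2^L})/\varpi$. By induction on $i$,
whatever the divisions return,
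\[
 y_i\equiv\sum_{i\le j<L}b_j\varpi^{j-i}\pmod{\varpi^{L-i}} .
\]
Hence $y_i^{2^L}=b_i$ in $R_{2^p}$, and the divisions are allowed.

The binary digits of the coordinates of $y$ are computable in polynomial time
from the $b_i$. So the digits of $g(y)$ are given by a polynomial-size circuit
of \textsc{nand} gates on the $b_i$. The program evaluates each gate as
$1-bb'$, and recombines the output digits using the constants $2^j\zeta^i$.
\end{proof}

\paragraph{Normal polynomials}
Let $H$ be an indeterminate, which stands for the unknown $h=y-t$. For $j\ge0$,
define
\[
 M_j=w^{\lfloor j/2\rfloor}H^j,\qquad Z_j=w^{\lfloor j/2\rfloor}(H+t)^j .
\]
We write polynomials of $K[H]$ in the basis $(M_j)$. In this basis, $Z_j$ is the
sum of $M_j$ and terms of lower degree.

Fix an integer $k\ge1$. A polynomial $\sum_jf_jM_j$ is \emph{normal} if its
degree is less than $2k$ and all coordinates of all $f_j$ are multiples of
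$2^{-k}$ in $[-\frac12,\frac12]$. From any $F\in K[H]$ we obtain a normal
polynomial $\nf(F)$ in three steps:
\begin{itemize}
\item[(a)] for $j=\deg F,\dots,0$ in this order, subtract $\round{f_j}Z_j$,
where $f_j$ is the current coefficient of $M_j$;
\item[(b)] delete the terms of degree at least $2k$;
\item[(c)] round every coordinate to a nearest multiple of $2^{-k}$.
\end{itemize}

\begin{figure}[t]
\[
\begin{array}{l@{\qquad}l}
\text{Instruction}&\text{Polynomial}\\[2pt]\hline\\[-8pt]
\text{input}&\nf\bigl(2^{-p}(H+t)\bigr)\\[2pt]
\text{constant }c&\nf(2^{-p}c)\\[2pt]
z\pm z'&\nf(F\pm F')\\[2pt]
z\cdot z'&\nf(2^pFF')\\[2pt]
z/\varpi&\nf(F/\varpi)
\end{array}
\]
\caption{Evaluation rules. $F$ and $F'$ are the polynomials attached to the
operands $z$ and $z'$.}\label{fig:rules}
\end{figure}

\paragraph{The algorithm}
Construct the program of Lemma~\ref{lem:prog}, and let $T$ be its length. Set
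\[
 \beta=2nB,\qquad\Gamma=3\beta2^p,\qquad\theta_i=(2\Gamma)^i\cdot2\beta2^{-k},
\]
where $k$ is the least positive integer for which $\theta_T\le\delta$. Attach a
normal polynomial to each instruction by the rules of Figure~\ref{fig:rules}. If
$\sum_jf_jM_j$ is attached to the last instruction, output $c_1=f_1$ and
$c_0=f_0-f_1t$.

\subsection{Correctness}

Assume that $(t,w)$ is a $(B,\delta)$-hint for $y$. Then
$Z_j(h)=(wy^2)^{\lfloor j/2\rfloor}y^{j\bmod2}$ belongs to $R$. Also
$|M_j(h)|\le B\delta^{\lfloor j/2\rfloor}$, so that for every $i\ge0$,
\begin{equation}\label{eq:tail}
 \sum_{j\ge2i}|M_j(h)|\le4B\delta^i .
\end{equation}

\begin{lemma}\label{lem:nf}
A normal polynomial $F$ satisfies $|F(h)|\le\beta$. Every $F\in K[H]$ satisfies
$\dist{\nf(F)(h)-F(h)}\le\theta_0$.
\end{lemma}
\begin{proof}
The coefficients of a normal polynomial satisfy $|f_j|\le n/2$, so the first
claim follows from~\eqref{eq:tail} with $i=0$.

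Step (a) changes the value at $h$ by an element of $R$. After it, all
coordinates lie in $[-\frac12,\frac12]$. By~\eqref{eq:tail}, step (b) then
changes the value by at most $\beta\delta^k\le\beta2^{-k}$. Step (c) changes each
coefficient by at most $2^{-k}n/2$, hence the value by at most $\beta2^{-k}$.
\end{proof}

\begin{lemma}\label{lem:run}
There is a run of the program on input $y$ such that, for every $i\le T$, the
$i$-th value $z_i$ and the $i$-th polynomial $F_i$ satisfy
$\dist{F_i(h)-2^{-p}z_i}\le\theta_i$.
\end{lemma}
\begin{proof}
We construct the run by induction on $i$. Let $\theta=\theta_{i-1}\le1$. We show
that the error is at most $\Gamma\theta$ before normalization. By
Lemma~\ref{lem:nf}, it is then at most $\Gamma\theta+\theta_0\le\theta_i$
afterwards.

For the input and the constants, there is no error before normalization.
Otherwise, by induction hypothesis, the operands have representatives
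$z,z'\in R$ such that
\[
 F(h)=2^{-p}z+a,\qquad F'(h)=2^{-p}z'+a',\qquad |a|,|a'|\le\theta .
\]
We distinguish cases according to the instruction.
\begin{itemize}
\item For a sum or a difference, the error is at most $2\theta$.
\item For a product, we have
\[
 2^pF(h)F'(h)-2^{-p}zz'=2^p\bigl(aF'(h)+a'F(h)-aa'\bigr).
\]
Since $F$ and $F'$ are normal, the error is at most
$2^p(2\beta+1)\theta\le\Gamma\theta$.
\item A division is allowed by Lemma~\ref{lem:prog}, so $z\in\varpi R$. We let it
return the class of $z/\varpi\in R$. The error is $|a/\varpi|\le n\theta/2$.
\qedhere
\end{itemize}
\end{proof}

\subsection{Termination}

\begin{lemma}\label{lem:time}
The algorithm runs in polynomial time.
\end{lemma}
\begin{proof}
The integer $k=O(T\log\Gamma+\log(1/\delta))$ is polynomially bounded. A normal
polynomial is described by $O(nk^2)$ bits, so sizes do not grow from one
instruction to the next. Each rule thus applies $\nf$ to a polynomial
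$\sum_jf_jM_j$ of degree less than $4k$ and of polynomial size.

It remains to bound the numbers that occur in step (a). The multiplier of $Z_j$
in this step is
\[
 z_j=\Bigl\lfloor f_j-\sum_{l>j}U_{jl}z_l\Bigr\rceil,\qquad\text{where }
 U_{jl}=\binom ljt^{\,l-j}w^{\lfloor l/2\rfloor-\lfloor j/2\rfloor}
\]
and $f_j$ is the original coefficient. The $U_{jl}$ have polynomial size. Let
$W$ be the maximum of all $|U_{jl}|$ and all $|f_j|+n$. Then
$|z_j|\le W(1+\sum_{l>j}|z_l|)$, which gives $|z_j|\le(1+W)^{4k}$. As the $z_j$
have integer coordinates, they have polynomial size.
\end{proof}

\subsection{Proof of Theorem~\ref{th:eval}}

Termination is Lemma~\ref{lem:time}. By Lemmas~\ref{lem:prog} and~\ref{lem:run},
the last polynomial $F$ satisfies $\dist{F(h)-2^{-p}g(y)}\le\delta$. Its terms of
degree less than $2$ contribute $f_0+f_1h=c_1y+c_0$. By~\eqref{eq:tail} with
$i=1$, the other terms contribute at most $\beta\delta$. The total error is at
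most $(\beta+1)\delta\le4nB\delta$. \qed

\section{From key-dependent attacks to short vectors}\label{sec:red}

We fix $\A$, $Q$ and $\varepsilon$ as in Theorem~\ref{th:main}, and a
sufficiently large $n$ at which $\A$ has advantage at least $\varepsilon$. Let
\[
 P=\frac{n^3qQ}{r\varepsilon}\ \ge\ n^3 .
\]

\begin{definition}
A tuple $(J,u,v,d)$ is \emph{admissible} if $J\subseteq R$ is an ideal, $u\in J$
and $v\in J^2$ are nonzero, and $d>0$ is a rational number such that
\[
 d\,\|u\|\le4n,\qquad d^2\|v\|\le1/P^2 .
\]
\end{definition}

By~\eqref{eq:min} we have $\rho(J)^2\le\|v\|$. Hence an admissible tuple
satisfies
\begin{equation}\label{eq:adm}
 d\,\rho(J)\le1/P .
\end{equation}

\begin{proposition}\label{prop:decode}
There is a polynomial-time algorithm, using $\A$ as a subroutine, that takes an
admissible tuple $(J,u,v,d)$ and a point $\tau\in K$. If $\|x-\tau\|\le d$ for
some $x\in J^{-1}$, it outputs $x$ with probability at least $1-2^{-n}$.
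\end{proposition}

We prove this proposition in the next two subsections. The algorithm makes $\A$
play the real game or the ideal game according to one bit of the unknown. It
does not know which game is being played, and the behavior of $\A$ tells it.

\subsection{Simulation rules}

Define
\[
 y=ux,\quad t=u\tau,\quad w=v/u^2,\quad h=y-t,\quad B=4n^2,\quad\delta=n^2/P^2 .
\]
The algorithm knows $t$ and $w$. They form a $(B,\delta)$-hint for $y$. Indeed,
$y\in R$ and $wy^2=vx^2\in R$, and we have
\[
 |h|\le|u|\,|x-\tau|\le n\|u\|d\le B,\qquad
 |wh^2|\le|v|\,|x-\tau|^2\le n^{3/2}\|v\|d^2\le\delta .
\]
Let $p=\lceil2\log P\rceil$. Since $2^p>2B$, the element $y$ is computed in
polynomial time from $t$ and $y\bmod2^p$, by taking in each coordinate the
representative closest to $t$. It is therefore enough to find each of the $np$
bits of $y\bmod2^p$. We fix one of them and call it the \emph{target bit}.

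We need one more function of $y$, which serves to make the error spherical. For
$n\ge64$ we have $n|h|^2\le16n^5\le r^2/4$. Let $\kappa\in\KR$ be the element
whose embeddings are the positive real numbers
$\varphi(\kappa)=(r^2/2-n|\varphi(h)|^2)^{1/2}$. It satisfies
\begin{equation}\label{eq:kappa}
 \kappa\bar\kappa+nh\bar h=r^2/2,
\end{equation}
and it can be approximated from $y$ and $t$ in time polynomial in the precision.

When $\A$ asks for $\ell$ keys, the simulator draws uniform
$s'_1,\dots,s'_\ell\in R_q$. This implicitly defines the keys
$s_i=y+s'_i\bmod q$, which are uniform and independent. A query $(i,f)$ is
answered in four steps, with fresh randomness.

\begin{description}
\item[$S_1$ (Evaluation)] Draw a uniform $m_0\in R_q$ and $e_1\leftarrow D_1$.
Consider
\[
 m=\begin{cases}f(s_1,\dots,s_\ell)&\text{if the target bit is }0,\\
 m_0&\text{if the target bit is }1,\end{cases}
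 \qquad\mu=m+\kappa e_1\in\KR/qR .
\]
The simulator does not know $\mu$, but $\mu$ is an efficiently approximable
function of $y\bmod2^p$ and of known data. So the simulator can build a
polynomial-size circuit $g$ such that $2^{-p}g(y)$ is within $2^{-p}$ of $-\mu/q$
in each coordinate, modulo $R$. The values of $g$ on other inputs do not matter.
Apply Theorem~\ref{th:eval} to $g$ to obtain $c_0$ and $c_1$.

\item[$S_2$ (Randomization)] Draw $\xi\leftarrow D_\omega$ with
$\omega=\sqrt n\,\rho(J)$. Draw $z\in J$ whose class is uniform in the finite
group $J/uR$, using the Smith normal form. Set
\[
 \tilde a=q\Bigl(c_1+\frac{\xi+z}{u}\Bigr)\in\KR/qR,\qquad
 \tilde b=q(\xi\tau-c_0).
\]

\item[$S_3$ (Rounding)] Draw $\nu\leftarrow D_{R-\tilde a,\sqrt n}$ and set
$a=\tilde a+\nu\in R_q$.

\item[$S_4$ (Output)] Draw $e_2\leftarrow D_{r/\sqrt2}$ and answer $(a,b)$, where
$b=\round{\tilde b+\nu t+as'_i+e_2}\bmod q$.
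\end{description}

\subsection{Correctness}

\begin{lemma}\label{lem:sim}
The view of $\A$ in the simulation is within $\varepsilon/8$ of its view in the
real game if the target bit is $0$, and of its view in the ideal game if the
target bit is $1$.
\end{lemma}
\begin{proof}
Fix the keys and the interaction up to some query. Condition also on $m_0$ and
$e_1$, which determine $m$, $c_0$ and $c_1$. By Theorem~\ref{th:eval}, there is
a fixed $\theta\in\KR$ such that
\[
 c_1y+c_0+\mu/q\equiv\theta\pmod R,\qquad
 |\theta|\le4nB\delta+n2^{-p}\le17n^5/P^2 .
\]
Since $y/u=x$ and $zx\in R$, we have, modulo $qR$,
\[
 \tilde ay\equiv q(c_1y+\xi x)\equiv\tilde b-\mu+\psi,
 \qquad\text{where }\psi=q\bigl(\theta+\xi(x-\tau)\bigr).
\]
As $\nu t=\nu y-\nu h$, it follows that
$\tilde b+\nu t\equiv ay+\mu-\nu h-\psi$. Hence
\begin{equation}\label{eq:answer}
 b=as_i+m+\round{\kappa e_1-\nu h+e_2-\psi}\pmod q .
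\end{equation}
We now modify the distribution of $(a,b)$ three times.

\begin{enumerate}
\item \emph{We delete $\psi$ from~\eqref{eq:answer}.} We have
$\|\xi(x-\tau)\|\le\sqrt n\,d\,\|\xi\|$. By Lemma~\ref{lem:gauss}(3)
and~\eqref{eq:adm}, the expectation of this quantity is at most
$n\omega d\le n^{3/2}/P$. Using $P\ge n^3$, we get
\[
 \mathbb E\|\psi\|\le q\Bigl(\frac{17n^5}{P^2}+\frac{n^{3/2}}P\Bigr)
 \le\frac{18n^2q}P=\frac{18\,r\varepsilon}{nQ}.
\]
The variable $e_2$ is independent of $(a,\nu,\psi)$. By
Lemma~\ref{lem:gauss}(3), the change is at most
$\sqrt2\,\mathbb E\|\psi\|/r\le26\varepsilon/(nQ)$. From now on, the answer
depends on $\xi$ and $z$ only through $\tilde a$.

\item \emph{We replace $\tilde a$ by a uniform element of $\KR/qR$.}
By~\eqref{eq:min} we have $\omega\ge\sqrt n/\lambda_1(J^*)$, so $\xi\bmod J$ is
within $2^{-n}$ of uniform. Then $\xi+z$ is within $2^{-n}$ of uniform modulo
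$uR$. Multiplication by $q/u$ maps the uniform distribution on $\KR/uR$ to the
uniform distribution on $\KR/qR$. The change is thus at most $2^{-n}$.

\item \emph{We replace $(a,\nu)$ by a uniform $a\in R_q$ and an independent
$\nu\leftarrow D_{\sqrt n}$.} When $\tilde a$ is uniform, the pair $(a,\nu)$ has
density $q^{-n}G_{\sqrt n}(\nu)/G_{\sqrt n}(R+\nu)$ on $R_q\times\KR$, because
$R-\tilde a=R+\nu$. By Lemma~\ref{lem:gauss}(1) applied to $R$, the denominator
is $n^{n/2}$ up to a factor $1\pm2^{-n}$. The change is at most $2^{-n}$.
\end{enumerate}

These bounds, and the resulting distribution of $(a,\nu,e_2)$, do not depend on
$m_0$ and $e_1$. We remove the conditioning. Now $a$, $\nu$, $e_2$, $m_0$ and
$e_1$ are independent, and $\kappa e_1-\nu h+e_2$ is a centered Gaussian. Its
covariance operator is multiplication by
\[
 \frac1{2\pi}\Bigl(\kappa\bar\kappa+nh\bar h+\frac{r^2}2\Bigr)=\frac{r^2}{2\pi},
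\]
by~\eqref{eq:kappa}. Its distribution is therefore $D_r$, and the answer is
$(a,\ as_i+m+e)$ with $e\leftarrow\chi$. If the target bit is $0$, this is the
answer of the real game. If it is $1$, then $m=m_0$ and the answer is uniform.

Summing over the queries, and counting the finite precision, the distance is at
most $26\varepsilon/n+3Q2^{-n}$. This is less than $\varepsilon/8$ for large $n$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:decode}]
Estimate the probability that $\A$ outputs $1$ in the ideal game. For each of
the $np$ target bits, estimate the same probability in the simulation. By
Hoeffding's inequality, polynomially many runs give all these estimates within
$\varepsilon/8$, except with probability $2^{-n}$.

By Lemma~\ref{lem:sim}, the estimate for a bit equal to $1$ is within
$3\varepsilon/8$ of the ideal estimate. The estimate for a bit equal to $0$
differs from it by at least $5\varepsilon/8$. We thus learn $y\bmod2^p$, then
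$y$, and finally $x=y/u$.
\end{proof}

\subsection{Taking square roots}

\begin{proposition}\label{prop:sqrt}
There is a quantum polynomial-time algorithm that, given an ideal
$J\subseteq R$ and a nonzero $v\in J^2$, outputs with probability
$1-2^{-\Omega(n)}$ a nonzero $u\in J$ such that
$\|u\|\le4nP\sqrt{\|v\|}$.
\end{proposition}
\begin{proof}
Start with the vector $u\in J$ given by LLL. As long as
$\|u\|>4nP\sqrt{\|v\|}$, we shorten $u$ as follows.

Choose a rational $d$ with $2n\le d\|u\|\le4n$. Then $(J,u,v,d)$ is admissible.
By~\eqref{eq:min} and~\eqref{eq:adm}, we have $\lambda_1(J^*)\ge Pd>2d$. Since
$J^*$ is the conjugate of $J^{-1}$, Proposition~\ref{prop:decode} implements the
oracle of Lemma~\ref{lem:regev}. We obtain a sample $u'$ whose distribution is
within $2^{-\Omega(n)}$ of $D_{J,\sigma}$, where $\sigma=\sqrt n/(\sqrt2\,d)$.

We have $\sigma\ge1/d\ge P\rho(J)$, so $\det J/\sigma^n\le P^{-n}$. By
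Lemma~\ref{lem:gauss}(2), except with probability $2^{-\Omega(n)}$,
\[
 0<\|u'\|\le\sigma\sqrt n=\frac n{\sqrt2\,d}\le\frac{\|u\|}2 .
\]
We replace $u$ by $u'$, and abort if these inequalities fail. Initially
$\|u\|\le2^n\rho(J)$, and no nonzero element of $J$ is shorter than $\rho(J)$.
Hence there are at most $n$ successful iterations.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}

Let $I\subseteq R$ be a nonzero ideal, and let $I_j=I^{2^j}$ for
$0\le j\le\log n$. These ideals have norm at most $\mathrm N(I)^n$, and their
Hermite normal forms are computed in polynomial time by successive squarings. By
downward induction on $j$, we find nonzero elements $u_j\in I_j$ such that
\[
 \|u_j\|\le(4nP)^2\cdot2^{2^j}\cdot\rho(I_j).
\]
For $j=\log n$, LLL gives such an element. Given $u_j$ with $j\ge1$, apply
Proposition~\ref{prop:sqrt} to $J=I_{j-1}$ and $v=u_j$. Since
$\rho(I_j)=\rho(I_{j-1})^2$, the output satisfies
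\[
 \|u_{j-1}\|\le4nP\cdot4nP\cdot2^{2^{j-1}}\cdot\rho(I_{j-1}),
\]
as required. There are $\log n$ successive calls, so the algorithm runs in
polynomial time and succeeds with probability $1-2^{-\Omega(n)}$. Finally,
by~\eqref{eq:min},
\[
 \|u_0\|\le32n^2P^2\rho(I)\le\gamma\lambda_1(I). \tag*{\qed}
\]

\subsection{Small keys and plain LWE}\label{sec:cor}

\begin{proof}[Proof of Corollary~\ref{cor:kdm}]
For Ring-LWE with uniform keys, a non-negligible advantage is at least an
inverse polynomial $\varepsilon$ for infinitely many $n$. The factor $\gamma$ of
Theorem~\ref{th:main} is then polynomially bounded, which contradicts
Assumption~\ref{as:svp}.

For small keys we use the transformation of~\cite{ACPS09}. We first check that
units are frequent in $R_q$. Their proportion is
$\prod_{\mathfrak p\mid q}(1-1/\mathrm N(\mathfrak p))$. The prime above $2$, if
it divides $q$, contributes $1/2$. Above each odd prime factor of $q$ there are
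at most $n$ primes of $R$, with a common norm congruent to $1$ modulo $2n$.
Distinct prime factors give distinct norms. The $j$-th smallest of these norms
exceeds $2nj$, so it contributes at least $(1-1/(2nj))^n\ge1-1/(2j)$. The
proportion of units is therefore at least $1/(4\log q)$.

We now simulate the game with small keys from the game with uniform keys. For
each $i$, repeat the query $(i,0)$ until the answer $(a_i,b_i)$ has $a_i$
invertible. Polynomially many attempts suffice, except with negligible
probability. In the real game, the elements $\hat s_i=b_i-a_is_i$ are independent
samples of $\chi$, and they serve as the small keys. A circuit in the $\hat s_i$
is a circuit in the $s_i$, so each query $(i,f)$ can be forwarded. Transform the
answer $(a,b)$ into
\[
 (\hat a,\hat b)=(-a/a_i,\ b+\hat ab_i).
\]
In the real game, $\hat a$ is uniform and
$\hat b=\hat a\hat s_i+e+f(\hat s_1,\dots,\hat s_\ell)$. In the ideal game, the
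pair is uniform. So the advantage is preserved up to a negligible amount.

For plain LWE, with either kind of keys, identify $\Z_q^n$ with $R_q$ and view
the values of $f$ as constants of $R_q$. Replace an answer $(a,b)$ by $\bar a$
and the constant coordinate of $b$. The constant coordinate of $as_i$ is
$\langle\bar a,s_i\rangle$, so this maps each Ring-LWE game to the corresponding
LWE game.
\end{proof}

\section{Fully homomorphic encryption with key cycles}\label{sec:fhe}

For a public-key scheme that encrypts bits, the adversary chooses $\ell$ and
receives $\ell$ independent public keys. It adaptively submits pairs $(i,f)$,
where $f$ is a Boolean circuit of the $\ell$ secret keys. The scheme is
\emph{fully KDM-secure} if no adversary distinguishes, with non-negligible
advantage, encryptions of the values of $f$ under the $i$-th public key from
encryptions of $0$. Constant functions give IND-CPA security. Longer messages
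are encrypted bit by bit.

\begin{theorem}\label{th:fhe}
Under Assumption~\ref{as:svp}, there is a public-key encryption scheme with the
following properties. Its key generation takes only the security parameter as
input.
\begin{enumerate}
\item (Homomorphism) Using the public key, any Boolean circuit can be evaluated
on ciphertexts in time polynomial in $n$ and in the size of the circuit. The
result has the size of a fresh ciphertext. Except with negligible probability
over the keys and the input ciphertexts, it decrypts correctly for all circuits.
\item (Security) The scheme is fully KDM-secure.
\end{enumerate}
\end{theorem}

We use Regev's scheme with an additional error term, as in~\cite{ACPS09}. The
bootstrapping key consists of ciphertexts of Gentry, Sahai and
Waters~\cite{GSW13}, used with branching programs as proposed by Brakerski and
Vaikuntanathan~\cite{BV14}. We give the details, so as to check that the whole
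public key fits Definition~\ref{def:kdm} with a polynomial modulus.

\subsection{The scheme}

Let $r=n^3$ and $q=n^C$, for an integer constant $C$ chosen below. Let
$N=(n+1)\log q$ and $m=N+2n$. Given a key $s\in\Z_q^n$, the \emph{phase} of
$c=(a,b)\in\Z_q^n\times\Z_q$ is $\ph(c)=b-\langle a,s\rangle$. It is linear in
$c$. Let $g_1,\dots,g_N$ be the unit vectors of $\Z_q^{n+1}$ multiplied by the
powers of two below $q$. Let $\bits(c)\in\{0,1\}^N$ be the binary decomposition
of $c$, so that $c=\sum_j\bits(c)_j\,g_j$.

\begin{description}
\item[Keys] The secret key is a uniform $s\in\Z_q^n$, with bits
$\sigma_1,\dots,\sigma_{n\log q}$. The public key contains a uniform
$A\in\Z_q^{m\times n}$ and $\mathbf b=As+\mathbf e$, where
$\mathbf e\leftarrow\chi_1^m$. For each bit $\sigma_i$ and each $j\le N$, it also
contains
\[
 k_{ij}=\bigl(a,\ \langle a,s\rangle+e+\sigma_i\ph(g_j)\bigr),
\]
with a fresh uniform $a$ and a fresh $e\leftarrow\chi_1$.
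\item[Encryption] To encrypt $\mu\in\{0,1\}$, draw a uniform
$\mathbf z\in\{0,1\}^m$ and $e'\leftarrow\chi_1$, and output
$(\mathbf z^{\top}A,\ \mathbf z^{\top}\mathbf b+e'+\mu q/2)$.
\item[Decryption] Output $1$ if $\ph(c)$ is closer to $q/2$ than to $0$ modulo
$q$, and $0$ otherwise.
\end{description}

\subsection{Homomorphic evaluation}

Except with negligible probability, all errors drawn for the key and for the
input ciphertexts are at most $n^4$ in absolute value. Assume that this is the
case. The phase of a fresh ciphertext is within $(m+1)n^4$ of $\mu q/2$.
Moreover, for any $c$, the vector $c\odot k_i=\sum_j\bits(c)_j\,k_{ij}$ has phase
within $Nn^4$ of $\sigma_i\ph(c)$.

It suffices to evaluate a \textsc{nand} gate on two ciphertexts. The
\textsc{nand} of their decryptions is a function of the bits $\sigma_i$. Since a
phase is an iterated sum, this function has a circuit of depth $O(\log N)$. By
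Barrington's theorem~\cite{Bar89}, we can compute from it a permutation branching
program of width $5$ and length at most $N^{C_0}$, where $C_0$ is an absolute
constant. Each instruction reads a bit $\sigma_i$ and moves the current state
by one of two permutations $\pi_0,\pi_1$ accordingly. The function equals $1$
exactly when the program ends in a designated accepting state.

We keep five vectors $c_1,\dots,c_5$, one for each state. Initially the vector of
the starting state is $(0,q/2)$, and the others are zero. An instruction replaces
each $c_j$ by
\[
 c_{\pi_0^{-1}(j)}+\bigl(c_{\pi_1^{-1}(j)}-c_{\pi_0^{-1}(j)}\bigr)\odot k_i .
\]
The phase of this vector is within $Nn^4$ of that of
$c_{\pi_{\sigma_i}^{-1}(j)}$. At the end, the vector of the accepting state has
phase within $N^{C_0+1}n^4$ of $\mu q/2$, where $\mu$ is the output of the gate.

Take an integer $C>C_0+5$. For large $n$, this error and the error of a fresh
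ciphertext are less than $q/4$. The bound does not depend on the errors of the
two operands, so gates can be composed indefinitely. This proves the first part
of Theorem~\ref{th:fhe}.

\subsection{Security}

We simulate the public-key game from the LWE game of Corollary~\ref{cor:kdm}. The
rows of $(A,\mathbf b)$ are answers to the query $f=0$. Each $k_{ij}$ is the
answer to the query $s\mapsto\sigma_i\ph(g_j)$. So all $\ell$ public keys are
obtained from the oracle.

Suppose that the adversary asks for an encryption of $f(s_1,\dots,s_\ell)$ under
the $i$-th public key, which contains $(A,\mathbf b)$. Draw a uniform
$\mathbf z\in\{0,1\}^m$, query the oracle on key $i$ with the function
\[
 (s_1,\dots,s_\ell)\mapsto
 \mathbf z^{\top}(\mathbf b-As_i)+f(s_1,\dots,s_\ell)\,q/2,
\]
and return its answer. In the real LWE game, this answer is
\[
 \bigl(a,\ \langle a,s_i\rangle+\mathbf z^{\top}\mathbf e+e'
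 +f(s_1,\dots,s_\ell)\,q/2\bigr),
\]
where $a$ is uniform and independent of $\mathbf z$. A true ciphertext is given by
the same expression with $a=\mathbf z^{\top}A$.

The maps $\mathbf z\mapsto\mathbf z^{\top}A$ form a universal hash family on
$\{0,1\}^m$, and $\mathbf z^{\top}\mathbf e\bmod q$ takes at most $q$ values. By
the leftover hash lemma with side information~\cite[Lemma~2.4]{DORS08}, the
distance between $(\mathbf z^{\top}A,\mathbf z^{\top}\mathbf e)$ and
$(a,\mathbf z^{\top}\mathbf e)$, averaged over $A$ and $\mathbf e$, is at most
$\frac12\sqrt{q^{n+1}/2^m}\le2^{-n}$. For an adversary making $Q$ queries, the
simulation is therefore within $\ell Q2^{-n}$ of the public-key game.

In the ideal LWE game, all public keys and ciphertexts of the simulation are
uniform. By Corollary~\ref{cor:kdm}, the game with key-dependent messages is
indistinguishable from this uniform game. The same argument, with each $f$
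replaced by $0$, applies to the game with encryptions of $0$. The two public-key
games are thus indistinguishable, which completes the proof of
Theorem~\ref{th:fhe}. \qed

\section{Conclusions}\label{sec:concl}

Under the worst-case assumption behind Ring-LWE, key cycles do not weaken LWE or
Ring-LWE encryption, whatever efficient functions of the keys are encrypted. This
gives full KDM security in the standard model, and it removes the circularity
hypothesis from lattice-based fully homomorphic encryption.

The result is asymptotic. It needs errors of width at least $n^3$, and the
approximation factor depends on the number of queries and on the advantage. It
does not justify the very small errors and the binary or ternary keys chosen in
implementations. Chosen-ciphertext attacks and adaptive corruptions, which
matter for symbolic soundness against active intruders, are also outside our
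model.

The main remaining question is whether ideal lattices are needed. Our proof
relies on the fact that $I^n$ has the same dimension as $I$, so that LLL loses no
more on the power than on the ideal itself. Tensor powers of a general lattice do
not have this property. Circular security from worst-case problems on general
lattices, or from LWE alone, remains open.

\begin{thebibliography}{99}\small

\bibitem{AR02} M.~Abadi and P.~Rogaway. Reconciling two views of cryptography (the computational soundness of formal encryption). \emph{J. Cryptology} 15(2), 2002.

\bibitem{ABHS05} P.~Ad\~ao, G.~Bana, J.~Herzog, and A.~Scedrov. Soundness of formal encryption in the presence of key-cycles. In \emph{ESORICS}, 2005.

\bibitem{AP16} N.~Alamati and C.~Peikert. Three's compromised too: Circular insecurity for any cycle length from (Ring-)LWE. In \emph{CRYPTO}, 2016.

\bibitem{App14} B.~Applebaum. Key-dependent message security: Generic amplification and completeness. \emph{J. Cryptology} 27(3), 2014.

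\bibitem{ACPS09} B.~Applebaum, D.~Cash, C.~Peikert, and A.~Sahai. Fast cryptographic primitives and circular-secure encryption based on hard learning problems. In \emph{CRYPTO}, 2009.

\bibitem{Ban93} W.~Banaszczyk. New bounds in some transference theorems in the geometry of numbers. \emph{Math. Ann.} 296, 1993.

\bibitem{BHHI10} B.~Barak, I.~Haitner, D.~Hofheinz, and Y.~Ishai. Bounded key-dependent message security. In \emph{EUROCRYPT}, 2010.

\bibitem{Bar89} D.~A. Barrington. Bounded-width polynomial-size branching programs recognize exactly those languages in NC$^1$. \emph{J. Comput. Syst. Sci.} 38(1), 1989.

\bibitem{BRS02} J.~Black, P.~Rogaway, and T.~Shrimpton. Encryption-scheme security in the presence of key-dependent messages. In \emph{SAC}, 2002.

\bibitem{BHHO08} D.~Boneh, S.~Halevi, M.~Hamburg, and R.~Ostrovsky. Circular-secure encryption from decision Diffie-Hellman. In \emph{CRYPTO}, 2008.

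\bibitem{Bra12} Z.~Brakerski. Fully homomorphic encryption without modulus switching from classical GapSVP. In \emph{CRYPTO}, 2012.

\bibitem{BGV12} Z.~Brakerski, C.~Gentry, and V.~Vaikuntanathan. (Leveled) fully homomorphic encryption without bootstrapping. In \emph{ITCS}, 2012.

\bibitem{BGK11} Z.~Brakerski, S.~Goldwasser, and Y.~T. Kalai. Black-box circular-secure encryption beyond affine functions. In \emph{TCC}, 2011.

\bibitem{BLPRS13} Z.~Brakerski, A.~Langlois, C.~Peikert, O.~Regev, and D.~Stehl\'e. Classical hardness of learning with errors. In \emph{STOC}, 2013.

\bibitem{BV11a} Z.~Brakerski and V.~Vaikuntanathan. Fully homomorphic encryption from Ring-LWE and security for key dependent messages. In \emph{CRYPTO}, 2011.

\bibitem{BV11b} Z.~Brakerski and V.~Vaikuntanathan. Efficient fully homomorphic encryption from (standard) LWE. In \emph{FOCS}, 2011.

\bibitem{BV14} Z.~Brakerski and V.~Vaikuntanathan. Lattice-based FHE as secure as PKE. In \emph{ITCS}, 2014.

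\bibitem{CL01} J.~Camenisch and A.~Lysyanskaya. An efficient system for non-transferable anonymous credentials with optional anonymity revocation. In \emph{EUROCRYPT}, 2001.

\bibitem{CLTV15} R.~Canetti, H.~Lin, S.~Tessaro, and V.~Vaikuntanathan. Obfuscation of probabilistic circuits and applications. In \emph{TCC}, 2015.

\bibitem{CCZ10} H.~Comon-Lundh, V.~Cortier, and E.~Z\u{a}linescu. Deciding security properties for cryptographic protocols. Application to key cycles. \emph{ACM Trans. Comput. Logic} 11(2), 2010. arXiv:0708.3564.

\bibitem{Cop97} D.~Coppersmith. Small solutions to polynomial equations, and low exponent RSA vulnerabilities. \emph{J. Cryptology} 10(4), 1997.

\bibitem{CDW17} R.~Cramer, L.~Ducas, and B.~Wesolowski. Short Stickelberger class relations and application to Ideal-SVP. In \emph{EUROCRYPT}, 2017.

\bibitem{DORS08} Y.~Dodis, R.~Ostrovsky, L.~Reyzin, and A.~Smith. Fuzzy extractors: How to generate strong keys from biometrics and other noisy data. \emph{SIAM J. Comput.} 38(1), 2008.

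\bibitem{Gen09} C.~Gentry. Fully homomorphic encryption using ideal lattices. In \emph{STOC}, 2009.

\bibitem{Gen10} C.~Gentry. Toward basing fully homomorphic encryption on worst-case hardness. In \emph{CRYPTO}, 2010.

\bibitem{GHS12} C.~Gentry, S.~Halevi, and N.~P. Smart. Better bootstrapping in fully homomorphic encryption. In \emph{PKC}, 2012.

\bibitem{GSW13} C.~Gentry, A.~Sahai, and B.~Waters. Homomorphic encryption from learning with errors: Conceptually-simpler, asymptotically-faster, attribute-based. In \emph{CRYPTO}, 2013.

\bibitem{GS02} C.~Gentry and M.~Szydlo. Cryptanalysis of the revised NTRU signature scheme. In \emph{EUROCRYPT}, 2002.

\bibitem{HH09} I.~Haitner and T.~Holenstein. On the (im)possibility of key dependent encryption. In \emph{TCC}, 2009.

\bibitem{KW16} V.~Koppula and B.~Waters. Circular security separations for arbitrary length cycles from LWE. In \emph{CRYPTO}, 2016.

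\bibitem{LLL82} A.~K. Lenstra, H.~W. Lenstra, and L.~Lov\'asz. Factoring polynomials with rational coefficients. \emph{Math. Ann.} 261, 1982.

\bibitem{LPR13} V.~Lyubashevsky, C.~Peikert, and O.~Regev. On ideal lattices and learning with errors over rings. \emph{J. ACM} 60(6), 2013.

\bibitem{MTY11} T.~Malkin, I.~Teranishi, and M.~Yung. Efficient circuit-size independent public key encryption with KDM security. In \emph{EUROCRYPT}, 2011.

\bibitem{MR07} D.~Micciancio and O.~Regev. Worst-case to average-case reductions based on Gaussian measures. \emph{SIAM J. Comput.} 37(1), 2007.

\bibitem{MV24} D.~Micciancio and V.~Vaikuntanathan. SoK: Learning with errors, circular security, and fully homomorphic encryption. In \emph{PKC}, 2024.

\bibitem{Reg09} O.~Regev. On lattices, learning with errors, random linear codes, and cryptography. \emph{J. ACM} 56(6), 2009. arXiv:2401.03703.

\bibitem{WW23} B.~Waters and D.~Wichs. Universal amplification of KDM security: From 1-key circular to multi-key KDM. In \emph{CRYPTO}, 2023.

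\end{thebibliography}

\end{document}
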